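# The Robinson–Schensted correspondence for permutons: exact limit shapes and inversion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting Robinson–Schensted (RS) shape of a permutation sampled from an arbitrary density in the plane, through an explicit variational principle. This extends the Logan–Shepp–Vershik–Kerov theorem and proves Sjöstrand's triangular limit shape conjecture. We deduce the limit shape of Mallows permutations as $q\to1$. We also prove a Greene-type formula for the inverse RS correspondence and use it to prove Dubach's injectivity conjecture for permutons.

## 1. Introduction

Let $X\subset\mathbb R^2$ be a finite set with distinct abscissas and distinct ordinates. It defines a permutation, with RS tableaux $P,Q$ of shape $\lambda(X)$. Call increasing subsets *chains* and decreasing subsets *antichains*. Let $I_k(X)$ be the largest size of a union of $k$ chains, and $D_l(X)$ that of a union of $l$ antichains. Adding a point raises each by $0$ or $1$. By Greene's theorem [G], they count the boxes in the first $k$ rows and the first $l$ columns of $\lambda$. Hence
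$$I_k+D_l=|X|+kl\qquad\text{when } l=\lambda_k. \tag{1}$$

Throughout, $X_n$ consists of the first $n$ points of an i.i.d. sequence.

### Previous results

**The scale $\sqrt n$.** For uniform points in a square, the limit shape is due to Logan–Shepp [LS] and Vershik–Kerov [VK]. For regular densities, Deuschel and Zeitouni [DZ] found the asymptotics of the first row. For an arbitrary density $\rho$, Sjöstrand [Sj] proved that a limit shape exists and is obtained by maximizing
$$\int\rho\,\Phi\big(\sqrt{2|u_xu_y|/\rho}\big)$$
over monotone functions $u$. His function $\Phi$ comes from a subadditive ergodic theorem and was not identified. He showed that $\Phi'$ is the limit shape for uniform points in a diamond, and conjectured from simulations that $\Phi'(r)=(\sqrt2-r)_+$.

**Mallows permutations.** As $q\to1$, the asymptotics of the first row were found by Mueller–Starr [MS] and Bhatnagar–Peled [BP]. The latter paper asks about the measure induced on tableaux.

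**The scale $n$.** For a probability measure $\mu$ on $[0,1]^2$ with atomless marginals (a *pre-permuton*; a *permuton* if the marginals are uniform), Dubach [D] defined continuous tableaux describing the rows of linear length. He conjectured that they determine the increasing part $\mu^{\rm incr}$, the largest part of $\mu$ carried by countably many nondecreasing sets. He proved this for tableaux with one row.

To my knowledge, both conjectures and the Mallows limit shape were open.

### Results

Let $\rho$ be any probability density on $\mathbb R^2$. Define two classes of functions:

- $\mathcal U_r$ consists of the $u:\mathbb R^2\to[0,r]$ that are nonincreasing in $x$ and nondecreasing in $y$;
- $\mathcal V_s$ consists of the $v:\mathbb R^2\to[0,s]$ that are nondecreasing in both variables.

Such functions are measurable and differentiable almost everywhere [CC]. Put
$$g_u=\sqrt{|u_xu_y|},\qquad L(c,g)=c-(\sqrt c-g)_+^2,\qquad J(u)=\int L(\rho,g_u),$$
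$$F(r)=F_\rho(r)=\sup_{\mathcal U_r}J,\qquad G(s)=\sup_{\mathcal V_s}J.$$
On $\{\rho>0\}$ let $p_u=\min(1,g_u/\sqrt\rho)$, so that $L(\rho,g_u)=\rho\,p_u(2-p_u)$.

**Theorem A.** Sample $X_n$ from $\rho$. Almost surely, the following hold for every $r\ge0$ and every integer sequence with $k_n/\sqrt n\to r$.

(a) Both suprema are attained, $D_{k_n}(X_n)/n\to G(r)$, and
$$\frac{I_{k_n}(X_n)}n\longrightarrow F(r)=1-\min_{u\in\mathcal U_r}\int\Big(\sqrt\rho-\sqrt{|u_xu_y|}\Big)_+^2 .$$

(b) $F$ is concave and $C^1$ on $(0,\infty)$. Its derivative is strictly decreasing where positive, and $\int_0^\infty F'=1$. For every $r>0$, $\lambda_{k_n}(X_n)/\sqrt n\to F'(r)$.

(c) Let $r>0$, $u\in\mathcal U_r$ and $v\in\mathcal V_s$. Then
$$p_u+p_v=1\ \text{ a.e. on }\{\rho>0\},\qquad 2\int\rho\,p_up_v=rs \tag{2}$$
holds if and only if $u,v$ are maximizers and $s=F'(r)$.

(d) For $r>0$, the function $p=p_u$ is the same for all maximizers $u\in\mathcal U_r$. If $A_n$ is any largest union of $k_n$ chains, then $\frac1n\sum_{z\in A_n}\delta_z$ converges weakly to the measure with density $p(2-p)\rho$.

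**Corollary B.** Sjöstrand's conjecture holds: uniform points in a diamond have limit shape $(\sqrt2-r)_+$.

In particular, the conditional results of [Sj] on uniqueness and on the explicit limit surfaces of uniform permutations now hold unconditionally.

The Mallows$(n,q)$ law gives a permutation $\sigma$ probability proportional to $q^{\operatorname{inv}\sigma}$. On $[0,1]^2$ put $\rho_0=1$ and
$$\rho_\beta(x,y)=\frac{(\beta/2)\sinh(\beta/2)}{\big(e^{\beta/4}\cosh\frac{\beta(x-y)}2-e^{-\beta/4}\cosh\frac{\beta(x+y-1)}2\big)^2}.$$

**Theorem C.** Let $\lambda$ be the shape of a Mallows$(n,q_n)$ permutation. The following limits hold in probability.

(a) If $n(1-q_n)\to\beta\in\mathbb R$, then $\lambda_{\lfloor r\sqrt n\rfloor}/\sqrt n\to F_{\rho_\beta}'(r)$ for all $r>0$.

(b) If $q_n\to1$ and $n(1-q_n)\to\infty$, then for $0<r<\pi$,
$$\frac{\lambda_{\lfloor r/\sqrt{1-q_n}\rfloor}}{n\sqrt{1-q_n}}\longrightarrow s,\qquad\text{where}\quad r=2\arccos s-2s\operatorname{arccosh}(1/s).$$

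For the last theorem we encode tableaux as measures on $[0,1]\times\mathbb N$, where $\mathbb N=\{1,2,\dots\}$. For finite $X\subset(0,1]^2$, set
$$Q([0,x]\times\{a\})=\lambda_a\big(X\cap([0,x]\times[0,1])\big),$$
$$P([0,y]\times\{a\})=\lambda_a\big(X\cap([0,1]\times[0,y])\big).$$
Thus each entry in row $a$ gives a unit atom at level $a$. Dubach's tableaux of $\mu$ are defined by the same formulas, applied to restrictions of $\mu$. For a measure, $\lambda_1+\dots+\lambda_k$ is by definition the largest mass of a union of $k$ closed nondecreasing sets.

A *path of type $j$* is the graph of a nonincreasing function $[0,1]\to\{j,j+1,\dots,\infty\}$. Define
$$\Lambda_{P,Q}(x,y)=\sup\Big[Q\Big(\{t>x\}\cap\bigcup_{j\in E}\pi_j\Big)+P\Big(\{t>y\}\cap\bigcup_{j\notin E}\pi_j\Big)\Big],$$
where $t$ is the first coordinate. The supremum is over all $E\subset\mathbb N$ and all choices of one path $\pi_j$ of each type $j\in\mathbb N$.

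**Theorem D (inverse Greene theorem).** Let $R=[0,x]\times[0,y]$.

(a) For finite $X$, $\ |X\setminus R|=\Lambda_{P,Q}(x,y)$.

(b) For every pre-permuton $\mu$, $\ \mu^{\rm incr}([0,1]^2\setminus R)=\Lambda_{P,Q}(x,y)$.

In particular, Dubach's conjecture holds, with no restriction on the number of rows.

Theorem A rests on a sharp upper bound for chains winding around a cylinder (Section 2). We localize this bound and apply it to both chains and antichains. Identity (1) then forces both bounds to be attained. The use of monotone functions and thin parallelograms comes from [Sj], and (2) is an explicit counterpart of the PDE system there. The proof of Theorem A uses no theorem from [Sj], [LS] or [VK]. Section 6, on Theorem D, is independent of the other proofs.

## 2. A winding inequality

**Proposition 1.** Let $y_1,\dots,y_N$ be random variables in a fixed interval of integer length $B$, whose fractional parts are i.i.d. uniform. For all integers $k,l\ge1$,
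$$\mathbb E\,I_k(y_1\cdots y_N)\le \frac{k}{k+l}\,N+kl(B+1).$$

The proof uses a stationary Markov chain on rectangular tableaux. This chain is the *carrier* of the box-ball system; its stationary law and mean energy appear in [KL, KLO]. For $k=1$ it is a version of Hammersley's process on a circle [AD]. What we add is that the carrier controls winding chains.

Let $w$ be a word with distinct letters in $(0,1)$, and let $z\in[0,1]^k$. Define $\Gamma_w(z)$ as the largest total length of disjoint, possibly empty, increasing subsequences $C_1,\dots,C_k$ of $w$ such that every letter of $C_j$ is at most $z_j$. The next lemma is a form of the RSK isometry (see [DNV]).

**Lemma 2.** $\Gamma_w$ depends only on the Knuth class of $w$.

*Proof.* The Knuth moves are $bac\leftrightarrow bca$ and $acb\leftrightarrow cab$, where $a<b<c$. Going from right to left, increasing subsequences stay increasing. Going from left to right, we only need to repair a subsequence $C=C_-acC_+$.

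If $b$ is unused, replace $a$ by $b$ for the first move, and $c$ by $b$ for the second. Otherwise $b$ lies in another subsequence $C'=C'_-bC'_+$. For the two moves respectively, replace $(C,C')$ by
$$(C'_-bcC_+,\ C_-aC'_+)\qquad\text{or}\qquad(C'_-cC_+,\ C_-abC'_+).$$
The total length is unchanged, and no subsequence acquires a larger last letter. ∎

*Proof of Proposition 1.* Identify a tableau with its column word, which reads the columns from left to right, each in decreasing order. We use the standard properties of row and column insertion [F].

*The carrier.* Let $T$ be a rectangular tableau with $k$ rows, $l$ columns and distinct entries in $(0,1)$. Let $a$ be a new letter. Row insertion gives a tableau $U$ that is Knuth equivalent to $Ta$. Its shape is $(l+1,l^{k-1})$ or $(l^k,1)$. Put $e=1$ in the first case and $e=0$ in the second.

Reverse column insertion from the extra box gives a letter $a'$ and a $k\times l$ tableau $T'$ such that $a'T'$ is Knuth equivalent to $U$. For a fixed set of $kl+1$ letters, the maps $(T,a)\mapsto U$ and $(T',a')\mapsto U$ are both bijections onto the tableaux of these two shapes.

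Let $T$ be a uniformly chosen tableau on $kl$ i.i.d. uniform letters, and let $a$ be independent and uniform. Given the set of all letters, $(T,a)$ is uniformly distributed, and hence so is $(T',a')$. Therefore $T'$ has the law of $T$. By the hook formula for the number $f^\lambda$ of standard tableaux,
$$\mathbb P(e=1)=\frac{f^{(l+1,l^{k-1})}}{(kl+1)f^{(l^k)}}=\prod_{i=k}^{k+l-1}\frac i{i+1}=\frac k{k+l}. \tag{3}$$

We claim that
$$\Gamma_{Ta}(z)=\Gamma_{a'T'}(z)\le\Gamma_{T'}(z)+e. \tag{4}$$
The equality is Lemma 2, and the inequality is clear when $e=1$. When $e=0$, the letter $a'$ is the largest entry of the first column of $U$. So $a'T'$ begins with $k+1$ decreasing letters. Any $k$ increasing subsequences leave one of these unused. If $a'$ is used, that smaller unused letter can replace it. This proves (4).

*Following the chains.* Start from $T_0$ with the above law, independent of the $y_t$. Feed in the fractional parts $a_t$ of $y_t$, obtaining $T_t$ and $e_t$. By stationarity, each $e_t$ satisfies (3).

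Take any disjoint increasing subsequences $C_1,\dots,C_k$ of $y$. Let $z_j(t)$ be the fractional part of the last letter of $C_j$ up to time $t$, or $0$ if there is none. Put $\gamma_t=\Gamma_{T_t}(z(t))\in[0,kl]$.

If $y_t$ is unused, (4) gives $\gamma_t+e_t\ge\gamma_{t-1}$. If $y_t\in C_j$, then $z_j(t)=a_t$, so $a_t$ can be appended to the $j$th subsequence in the definition of $\Gamma_{T_{t-1}}(z(t))$. Thus
$$\gamma_t+e_t\ \ge\ \Gamma_{T_{t-1}}(z(t))+1\ \ge\ \gamma_{t-1}+1-l\,\mathbf 1\{z_j(t)<z_j(t-1)\}.$$
The second inequality holds because $\Gamma$ is monotone in $z$ and increasing subsequences of $T_{t-1}$ have length at most $l$.

Each $z_j$ decreases at most $B$ times, since each decrease raises the integer part along $C_j$. Summing over $t$ gives
$$\sum_j|C_j|\le\sum_te_t+klB+kl.$$
The right side does not depend on the $C_j$. Maximize over them and take expectations. ∎

## 3. Proof of Theorem A

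### 3.1 A local bound

For $z\in\mathbb R^2$, $m,h>0$ and $M\in\mathbb N$, consider the parallelogram
$$R=z+\Big\{(x,y):|x|\le \frac{Mh}{2m},\ |y-mx|\le\frac h2\Big\},\qquad |R|=\frac{Mh^2}m .$$

**Lemma 3.** Almost surely, for all such $R$, all $c,g\ge0$ and all sequences with $\limsup k_n/\sqrt n\le gh/\sqrt m$,
$$\limsup_n\frac{I_{k_n}(X_n\cap R)}n\le|R|\Big(L(c,g)+\frac cM\Big)+\int_R|\rho-c|. \tag{5}$$

*Proof.* First fix $R$ and $c,g>0$, and take $k_n=\lceil gh\sqrt{n/m}\rceil$. Let $\Pi$ be a Poisson process of intensity $nc$ on $R$. Given its abscissas, the ordinates divided by $h$ have i.i.d. uniform fractional parts and lie in an interval of length $M+1$. Proposition 1 gives
$$\mathbb E\,I_k(\Pi)\le nc|R|\frac k{k+l}+kl(M+2).$$
If $g<\sqrt c$, choose $l\sim(\sqrt c-g)h\sqrt{n/m}$. Then
$$\limsup_n\frac{\mathbb E\,I_{k_n}(\Pi)}{n|R|}\le g\sqrt c+g(\sqrt c-g)\Big(1+\frac2M\Big)\le L(c,g)+\frac cM.$$
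If $g\ge\sqrt c$, the final bound is trivial because $L(c,g)=c$.

The set $X_n$ can be coupled with a Poisson process of intensity $n\rho$ so that they differ in at most $\sqrt n$ points on average. On $R$, that process can be realized inside the union of $\Pi$ and a Poisson process of intensity $n(\rho-c)_+$. This proves (5) for expectations.

Moving one point changes $I_k(X_n\cap R)$ by at most one. The bounded differences inequality gives
$$\mathbb P\big(|I_k(X_n\cap R)-\mathbb EI_k(X_n\cap R)|>\varepsilon n\big)\le2e^{-2\varepsilon^2n}. \tag{6}$$
By Borel–Cantelli, (5) holds almost surely for all rational parameters at once.

Any $R$ lies in a parallelogram with the same $M$ and with rational parameters arbitrarily close to its own. The left side of (5) is monotone in $R$ and $k_n$, and the right side is continuous in the parameters. The general case follows. ∎

Fix an outcome for which Lemma 3 and its mirror image for antichains hold, and for which the empirical measure of $X_n$ converges weakly to $\rho$. The rest of the proof is deterministic.

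### 3.2 From the local bound to a global bound

**Lemma 4.** Along some subsequence, let $A_n\subset X_n$ be a union of $k_n$ chains, with $k_n/\sqrt n\to r<\infty$. Along a further subsequence, $\frac1n\sum_{z\in A_n}\delta_z$ converges weakly to a measure with density $\varphi$, and
$$\varphi\le L(\rho,g_u)\quad\text{a.e., for some }u\in\mathcal U_r.$$
The same holds for antichains, with $\mathcal V_r$ in place of $\mathcal U_r$.

*Proof.* These measures are dominated by the empirical measures of $X_n$. So a subsequence converges weakly, and its limit has a density $\varphi\le\rho$.

Let $\sqrt n\,u_n(x,y)$ be the size of the largest antichain in $A_n\cap([x,\infty)\times(-\infty,y])$. Then $u_n\in\mathcal U_{k_n/\sqrt n}$. If one point of $A_n$ lies northwest of another, it has a strictly larger value of $u_n$. Hence the level sets of $u_n$ in $A_n$ are chains. For any $R$, the set $A_n\cap R$ is therefore a union of at most $\sqrt n\operatorname{osc}_Ru_n+1$ chains, where $\operatorname{osc}=\sup-\inf$.

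Pass to a subsequence along which $u_n$ converges on $\mathbb Q^2$, and put $u=\limsup u_n\in\mathcal U_r$. On each cell of a fine rational grid, $u_n$ lies between its values at two corners. So for compact $R$, $\limsup\operatorname{osc}_Ru_n$ is at most the oscillation of $u$ on any neighbourhood of $R$.

Let $z$ be a Lebesgue point of $\varphi$ and $\rho$ at which $u$ is differentiable. Write $c=\rho(z)$ and $\nabla u(z)=(-a,b)$, where $a,b\ge0$. Fix $m$ and $M$, and let $R_h$ be the parallelogram centred at $z$. Since
$$-ax+by=b(y-mx)+(bm-a)x,$$
we have, as $h\to0$,
$$\limsup_n\operatorname{osc}_{R_h}u_n\le\frac h{\sqrt m}\big(\theta(m)+o(1)\big),\qquad\theta(m)=\sqrt m\,\big(b+M|b-a/m|\big).$$
Apply (5), divide by $|R_h|$ and let $h\to0$. This gives
$$\varphi(z)\le L(c,\theta(m))+c/M.$$
If $a,b>0$, then $\theta(a/b)=\sqrt{ab}$. If $a=0$, then $\theta(m)\to0$ as $m\to0$. If $b=0$, then $\theta(m)\to0$ as $m\to\infty$. In every case $\varphi(z)\le L(c,\sqrt{ab})+c/M$. Now let $M\to\infty$.

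The statement for antichains follows by reflection. ∎

### 3.3 Duality

**Lemma 5.** If $u\in\mathcal U_r$ and $v\in\mathcal V_s$, then $J(u)+J(v)\le1+rs$. Equality holds if and only if (2) holds.

*Proof.* We first show that
$$2\int g_ug_v\le\int\big(|u_x|v_y+u_yv_x\big)\le rs. \tag{7}$$
The first inequality is AM–GM. For the second, note that mollification preserves $\mathcal U_r$ and $\mathcal V_s$, and that the mollified gradients converge at every point of differentiability. By Fatou's lemma we may assume that $u,v$ are smooth.

Add $\varepsilon\arctan(y-x)$ to $u$ and $\varepsilon\arctan(x+y)$ to $v$. The map $(u,v)$ is now injective: $v$ separates points that are comparable in the coordinatewise order, and $u$ separates all other pairs. Its absolute Jacobian is $|u_x|v_y+u_yv_x$, and its image has area at most $(r+\pi\varepsilon)(s+\pi\varepsilon)$. Changing variables and letting $\varepsilon\to0$ proves (7).

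Now use the identity
$$p(2-p)+p'(2-p')=1+2pp'-(1-p-p')^2.$$
It gives
$$J(u)+J(v)=1+2\int\rho\,p_up_v-\int\rho\,(1-p_u-p_v)^2.$$
Since $\rho\,p_up_v\le g_ug_v$, the lemma follows from (7). ∎

Thus $F(r)+G(s)\le1+rs$ for all $r,s\ge0$. Call $(r,s)$ *tight* if equality holds.

### 3.4 Conclusion

**Parts (a) and (d).** For $r=0$, Lemma 4 gives $I_{k_n}/n\to0=F(0)$.

Let $r>0$, and put $l_n=\lambda_{k_n}\le n/k_n$. Choose a largest union of $k_n$ chains and a largest union of $l_n$ antichains. Every subsequence has a further subsequence along which $l_n/\sqrt n\to s<\infty$ and Lemma 4 applies to both unions. We obtain densities $\varphi\le L(\rho,g_u)$ and $\psi\le L(\rho,g_v)$, with $u\in\mathcal U_r$ and $v\in\mathcal V_s$. By (1) and Lemma 5,
$$1+rs=\int\varphi+\int\psi\le J(u)+J(v)\le F(r)+G(s)\le1+rs.$$
So equality holds throughout. The pair $(r,s)$ is tight, $u$ and $v$ are maximizers, $\varphi=\rho\,p_u(2-p_u)$ and $\int\varphi=F(r)$.

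Every maximizer $u'\in\mathcal U_r$ gives equality in Lemma 5 with this same $v$. Hence $p_{u'}=1-p_v=p_u$. The limits therefore do not depend on the subsequence. This proves (d) and, together with its reflection, (a).

**Parts (b) and (c).** The function $F$ is nondecreasing and concave because $k\mapsto I_k$ is. By reflection of the argument above, each $s>0$ belongs to a tight pair. So
$$\max_{r\ge0}\big(F(r)-rs\big)=1-G(s)\qquad(s>0).$$
Consequently, if $s>0$ is a supergradient of $F$ at $r$, then $(r,s)$ is tight. Conversely, if $(r,s)$ is tight with $s\ge0$, then $s$ is a supergradient at $r$ by Lemma 5.

Fix $r>0$, and let $p$ be as in (d). If $(r,s)$ is tight, then (2) gives
$$rs=2\int\rho\,p(1-p),$$
which determines $s$. The supergradients at $r$ thus form an interval in $[0,\infty)$ with at most one positive element. This interval is a single point. Hence $F$ is differentiable on $(0,\infty)$, and is $C^1$ by concavity.

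It follows that $(r,s)$ is tight exactly when $s=F'(r)$. With Lemma 5, this proves (c). Every subsequential limit of $\lambda_{k_n}/\sqrt n$ gave a tight pair, so $\lambda_{k_n}/\sqrt n\to F'(r)$. By reflection, each $s>0$ lies in only one tight pair, so $F'$ is strictly decreasing where positive.

If $F(0+)>0$, a diagonal argument would give $k_n=o(\sqrt n)$ with $\liminf I_{k_n}/n>0$, contradicting (a). So $F(0+)=0$, and likewise $G(0+)=0$. Finally, $F'(r)\le1/r$, and tightness gives $F(r)\ge1-G(F'(r))\to1$ as $r\to\infty$. Thus $\int_0^\infty F'=1$. ∎

## 4. Explicit shapes and limit tableaux

**Proposition 6.** Let $f$ be a probability density on $\mathbb R$, let $\beta>0$, and put
$$\rho(x,y)=\beta^{-1}f(y-x)\,\mathbf 1\{0<x+y<2\beta\}.$$
Suppose that $s>0$ and $r:=\int(\sqrt f-s/2)_+>0$. Then
$$F_\rho(r/\sqrt\beta)=\int(f-s^2/4)_+,\qquad F_\rho'(r/\sqrt\beta)=s\sqrt\beta.$$

*Proof.* Note that $r<\infty$, since $(\sqrt f-s/2)_+\le f/(2s)$. Take
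$$u=\frac1{\sqrt\beta}\int_{-\infty}^{y-x}\Big(\sqrt f-\frac s2\Big)_+,\qquad v=\frac s{2\sqrt\beta}\min\big((x+y)_+,2\beta\big).$$
Then $u\in\mathcal U_{r/\sqrt\beta}$ and $v\in\mathcal V_{s\sqrt\beta}$. On $\{\rho>0\}$ we have $p_v=\min(1,s/(2\sqrt f))=1-p_u$. Also
$$2\int\rho\,p_up_v=s\int(\sqrt f-s/2)_+=rs.$$
So (2) holds and Theorem A(c) applies. Finally, $J(u)=\int f(1-p_v^2)=\int(f-s^2/4)_+$. ∎

*Proof of Corollary B.* Take $\beta=1$ and $f=\frac12\mathbf 1_{[-1,1]}$, so that $\rho$ is uniform on a diamond. For $0<s<\sqrt2$ we get $r=\sqrt2-s$. Hence $F'(r)=\sqrt2-r$ on $(0,\sqrt2)$, and $F'$ vanishes beyond this interval by monotonicity. ∎

Theorem A also gives the limit tableaux, even in the presence of monotone singular parts. Define $F_\rho$ by the same supremum for any integrable $\rho\ge0$.

**Corollary 7.** Sample $X_n$ from a permuton $\mu=\mu^\nearrow+\mu^\searrow+\rho\,dx\,dy$, where $\mu^\nearrow$ and $\mu^\searrow$ are carried by countably many nondecreasing and nonincreasing sets respectively. For $R=[0,x]\times[0,y]$ and $r>0$, almost surely
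$$I_{\lfloor r\sqrt n\rfloor}(X_n\cap R)/n\longrightarrow\mu^\nearrow(R)+F_{\rho\mathbf 1_R}(r).$$
The cases $x=1$ and $y=1$ describe $P$ and $Q$.

*Proof.* Label each point by the component it was drawn from. Theorem A and the scaling $F_{c\rho}(r)=cF_\rho(r/\sqrt c)$ handle the third component. For $\varepsilon>0$ there is a fixed $j$ such that, eventually, $j$ chains cover all but $\varepsilon n$ points of the first component and $j$ antichains do so for the second. Put $k=\lfloor r\sqrt n\rfloor$. For the lower bound, use $j$ chains on the first component and $k-j$ on the third. For the upper bound, note that $k$ chains meet $j$ antichains in at most $kj=o(n)$ points. ∎

## 5. Proof of Theorem C

We use three known facts about Mallows permutations.

- If $n(1-q_n)\to\beta$, the empirical measure of the points $(i/n,\sigma(i)/n)$ converges in probability to $\rho_\beta$ ([St]; see [MS, Proposition 2.1]).
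- For $q<1$ and integers $t\ge1$, $\mathbb P(|\sigma(i)-i|\ge t)\le2q^t$ [BP, Theorem 1.1].
- The pattern on $m$ consecutive positions is Mallows$(m,q)$ [BP, Corollary 2.7].

It suffices to find the limit of $I_k/n$. Indeed, $\lambda_k$ lies between the forward and backward difference quotients of the concave sequence $I_k$, and the limits below are differentiable by Theorem A(b).

**(a)** Let $\mathbb P_n$ be the law on $([0,1]^2)^n$ with density proportional to $q_n^{\operatorname{inv}}$. The induced permutation is Mallows. It is independent of the sorted abscissas and sorted ordinates, which are uniform order statistics. So the empirical measure converges in probability to $\rho_\beta$ under $\mathbb P_n$. It also does so under $\mathbb Q_n=\rho_\beta^{\otimes n}$.

Up to a deterministic additive constant, $\frac1n\log\frac{d\mathbb P_n}{d\mathbb Q_n}$ equals
$$Y_n=(n\log q_n)\frac{\operatorname{inv}}{n^2}-\frac1n\sum_i\log\rho_\beta(z_i).$$
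The function $\log\rho_\beta$ is continuous on the closed square, and inversion density is weakly continuous at measures with atomless marginals. Therefore $Y_n$ is uniformly bounded and converges in probability to the same constant under both laws. Writing $K$ for relative entropy,
$$K(\mathbb P_n|\mathbb Q_n)+K(\mathbb Q_n|\mathbb P_n)=n\big(\mathbb E_{\mathbb P_n}Y_n-\mathbb E_{\mathbb Q_n}Y_n\big)=o(n).$$
Let $\mathcal A_n=\{|I_{k_n}/n-F_{\rho_\beta}(r)|>\varepsilon\}$, where $k_n/\sqrt n\to r$. By Theorem A and (6), which holds for any Borel set $R$, the probability $\mathbb Q_n(\mathcal A_n)$ is exponentially small. The entropy inequality gives
$$\mathbb P_n(\mathcal A_n)\le\frac{\log2+K(\mathbb P_n|\mathbb Q_n)}{-\log\mathbb Q_n(\mathcal A_n)}\longrightarrow0.$$

**(b)** Put $N=1/(1-q_n)$ and $k=\lfloor r\sqrt N\rfloor$. Fix $\beta>0$. As in [BP], cut $\{1,\dots,n\}$ into blocks of length $m=\lfloor\beta N\rfloor$ and a shorter remainder. Call $i$ *bad* if it lies in the remainder or if $\sigma(i)$ lies outside the block of $i$. By the displacement bound, the expected number of bad indices is at most $4Nn/m+m$.

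The other points form a direct sum over the blocks, and $I_k$ is additive on direct sums. So $I_k(\sigma)$ differs from the sum of $I_k$ over the block patterns by at most the number of bad indices. Applying the proof of (a) to each block gives
$$\limsup_n\mathbb E\,\big|I_k(\sigma)/n-F_{\rho_\beta}(r/\sqrt\beta)\big|\le4/\beta. \tag{8}$$

Dilate $\rho_\beta$ to the square $[0,\beta]^2$, which does not change $F$. In the coordinates $w=(x+y)/(2\beta)$ and $t=y-x$, the dilated measure has density
$$\frac{\frac12\sinh(\beta/2)}{\big(e^{\beta/4}\cosh(t/2)-e^{-\beta/4}\cosh(\beta(w-\frac12))\big)^2}\qquad\text{on }|t|<2\beta\min(w,1-w).$$
As $\beta\to\infty$, this converges pointwise on $(0,1)\times\mathbb R$ to the probability density $f(t)=\frac14\operatorname{sech}^2(t/2)$. By Scheffé's lemma it converges in $L^1$.

Since $L$ is $1$-Lipschitz in its first argument, $|F_\rho-F_{\rho'}|\le\|\rho-\rho'\|_1$. We may therefore compare with the density of Proposition 6 for this $f$. For $0<s<1$,
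$$r=\int(\sqrt f-s/2)_+=\int(\operatorname{sech}\tau-s)_+\,d\tau=2\arccos s-2s\operatorname{arccosh}(1/s),$$
and $r$ ranges over $(0,\pi)$. Proposition 6 gives
$$F_{\rho_\beta}(r/\sqrt\beta)\longrightarrow\Psi(r):=\int(f-s^2/4)_+,$$
and its case $\beta=1$ gives $\Psi'(r)=s$. By (8), $I_k(\sigma)/n\to\Psi(r)$ in probability. Hence $\sqrt N\lambda_k/n\to s$. ∎

## 6. Proof of Theorem D

For finitely many lines, [DNV] describes inverse RSK by a different last passage construction. The formula here counts each tableau entry at most once, and this is what lets us pass to infinitely many rows.

### 6.1 Growth diagrams

For (a), replace coordinates by ranks. Then $X$ is the graph of a permutation of $\{1,\dots,n\}$, and $0\le x,y\le n$ are integers.

We use Fomin's growth diagram in Viennot's edge form (see [D, §4.2]). Attach to each vertex $(i,j)$ of the grid the shape of $X\cap([0,i]\times[0,j])$. Label each edge by the row in which this shape grows, or by $0$ if it does not grow. The top boundary lists the rows $a_1,\dots,a_n$ of the entries $1,\dots,n$ of $Q$. The right boundary lists their rows $b_1,\dots,b_n$ in $P$.

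Read a down-right lattice path as a word. Write $H_a$ for a horizontal edge labelled $a$, and $V_b$ for a vertical edge labelled $b$. Fomin's inverse rules say that pushing the path southwest across one cell acts by
$$H_aV_b\to V_bH_a\quad(a\ne b\text{ or }a=b=0),\qquad H_aV_a\to V_{a-1}H_{a-1}\quad(a\ge1). \tag{9}$$
The cell contains a point of the permutation exactly when $a=b=1$.

### 6.2 A conserved quantity

For $S\subset\mathbb N$, let $N_S(t)=|S\cap[1,t]|$. Write $S\preceq S'$ if $N_S\le N_{S'}$ everywhere.

Assign sets $S_1\preceq S_2\preceq\cdots$ to the successive letters of a word. A letter $H_a$ *scores* if $a$ belongs to its set. A letter $V_b$ *scores* if $b\ge1$ and $b$ does not belong to its set. Let $\operatorname{Sc}$ be the largest possible number of scoring letters.

**Lemma 8.** The move $H_1V_1\to V_0H_0$ lowers $\operatorname{Sc}$ by one. Every other move in (9) preserves it.

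*Proof.* Suppose the two letters on one side of a move carry sets $S\preceq S'$. We give the two letters on the other side sets lying between $S$ and $S'$, leaving the rest of the assignment unchanged. The case $a=b=0$ is trivial.

*Case $a\ne b$.* If at most one letter scores, we keep that score by using one of $S,S'$ for both letters. If both score, it suffices to find $S''$ between $S$ and $S'$ with $a\in S''$ and $b\notin S''$.

For the order $H_aV_b$, we have $a\in S$ and $b\notin S'$. If $b\notin S$, take $S''=S$. Otherwise let $c\ge0$ be the largest integer below $b$ that is not in $S$. For $c\le t<b$,
$$N_{S'}(t)\ge N_{S'}(b)-(b-1-t)\ge N_S(b)-(b-1-t)=N_S(t)+1.$$
Hence $c\ge1$, and $S''=(S\setminus\{b\})\cup\{c\}$ works.

For the order $V_bH_a$, we have $b\notin S$ and $a\in S'$. If $b\notin S'$, take $S''=S'$. Otherwise let $c$ be the smallest integer above $b$ that is not in $S'$, or $\infty$ if there is none. For $b\le t<c$,
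$$N_S(t)\le N_S(b-1)+t-b\le N_{S'}(t)-1.$$
So $S''=(S'\setminus\{b\})\cup\{c\}$ works, with $c$ omitted if it is infinite.

*Case $a=b\ge2$.* With a common set, either pair scores exactly once. If either pair scores twice, then
$$c:=N_S(a-1)<N_{S'}(a-1).$$
For $H_aV_a$ this follows by comparing $N_S$ and $N_{S'}$ at $a$. For $V_{a-1}H_{a-1}$ it follows by comparing them at $a-2$.

The function
$$t\mapsto\min\Big(N_{S'}(t),\ \max\big(N_S(t),\,c+(t-a+1)_+\big)\Big)$$
vanishes at $0$ and has increments in $\{0,1\}$. So it equals $N_A$ for a set $A$ between $S$ and $S'$. Its values at $a-2,a-1,a$ are $c,c,c+1$, so $a\in A$ and $a-1\notin A$. Let $A'$ be obtained from $A$ by replacing $a$ with $a-1$. Then $S\preceq A\preceq A'\preceq S'$, and both pairs score twice with $(A,A')$.

*Case $a=b=1$.* The pair $H_1V_1$ scores once with a common set. It cannot score twice, because $1\in S$ implies $1\in S'$. The pair $V_0H_0$ never scores. ∎

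### 6.3 Proof of (a)

Start with the path from $(x,n)$ to $(n,y)$ along the top and right boundaries. Its word is
$$W=H_{a_{x+1}}\cdots H_{a_n}V_{b_n}\cdots V_{b_{y+1}}.$$
Push it across the whole rectangle $[x,n]\times[y,n]$. Let $m$ be the number of points in the cells crossed.

The final word consists of $V$'s followed by $H$'s, and has $2n-x-y-2m$ nonzero labels. All these letters score if we assign $\varnothing$ to the $V$'s and $\mathbb N$ to the $H$'s. By Lemma 8 and inclusion–exclusion,
$$\operatorname{Sc}(W)=2n-x-y-m=|X\setminus R|.$$

It remains to show that $\operatorname{Sc}(W)=\Lambda_{P,Q}(x,y)$. For $E\subset\mathbb N$, call a sequence $(S_t)$ an *$E$-family* if $S_t\preceq S_{t+1}\preceq E$ for all $t$. Given an assignment to $W$, insert a set $E$ between the $H$'s and the $V$'s, and take complements of the sets on the $V$'s. Complementation reverses $\preceq$. Therefore $\operatorname{Sc}(W)$ is the maximum of
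$$\#\{t>x:a_t\in S_t\}+\#\{t>y:b_t\in S'_t\}$$
over sets $E$, $E$-families $(S_t)$ and $(\mathbb N\setminus E)$-families $(S'_t)$.

Now $S\preceq S'$ means that for each $i$, the $i$th smallest element of $S$ is at least that of $S'$, with missing elements read as $\infty$. So the $i$th smallest elements of an $E$-family form a path whose type is the $i$th smallest element of $E$. This gives $\operatorname{Sc}(W)\le\Lambda_{P,Q}$.

Conversely, take paths $(\pi_j)_{j\in E}$. Sort their values at time $t$ as $z_1\le z_2\le\cdots$; only finitely many lie below any given level. Put
$$z'_0=0,\qquad z'_i=\max(z_i,z'_{i-1}+1).$$
Each $z_i'$ is nonincreasing in $t$ and is at least the $i$th smallest element of $E$. So the sets $S_t$ of finite $z'_i$ form an $E$-family.

The set $S_t$ contains every finite $z_i$. Indeed, if $i_0\le i$ is the last index with $z'_{i_0}=z_{i_0}$, then $z'_{i_0},\dots,z'_i$ are consecutive integers and $z'_{i_0}\le z_i\le z_i'$. The same construction applies to $\mathbb N\setminus E$. This gives $\Lambda_{P,Q}\le\operatorname{Sc}(W)$. ∎

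### 6.4 Proof of (b)

Let $\Lambda^{(d)}$ be obtained from $\Lambda$ by discarding the mass of $P$ and $Q$ at levels above $d$. Then
$$0\le\Lambda_{P,Q}-\Lambda^{(d)}_{P,Q}\le(P+Q)\big([0,1]\times\{a>d\}\big). \tag{10}$$
Only paths of type at most $d$ reach the first $d$ levels, and each path meets each level in an interval. Suppose that on these levels the distribution functions of $(P,Q)$ and $(P',Q')$ differ uniformly by at most $\delta$. Then
$$\big|\Lambda^{(d)}_{P,Q}-\Lambda^{(d)}_{P',Q'}\big|\le4d^2\delta. \tag{11}$$

We use two results of Dubach.

- The measures $\mu$ and $\mu^{\rm incr}$ have the same tableaux, and the mass of $\mu^{\rm incr}$ is $\sum_a\lambda_a(\mu)$ [D, Theorem 2.12].
- For samples from any pre-permuton $\nu$, almost surely $\lambda_a(X_n)/n\to\lambda_a(\nu)$ for each $a$ [D, Proposition 2.2].

If $\mu^{\rm incr}=0$, both sides of (b) vanish. Otherwise, by the first result and homogeneity, we may assume that $\mu=\mu^{\rm incr}$ and $\sum_a\lambda_a(\mu)=1$.

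Sample $X_n$ from $\mu$, and let $P_n,Q_n$ be its tableau measures divided by $n$. Apply the second result to the normalized restrictions of $\mu$ to $[0,x]\times[0,1]$ and $[0,1]\times[0,y]$. On each level, the distribution functions of $P_n,Q_n$ then converge almost surely, at all rational points, to those of $P,Q$. The limits are continuous because $\mu$ has atomless marginals. By monotonicity, the convergence is uniform.

The mass of each of $P_n,Q_n$ above level $d$ tends to $1-\sum_{a\le d}\lambda_a(\mu)$, which tends to $0$ as $d\to\infty$. Thus (10) and (11) give $\Lambda_{P_n,Q_n}\to\Lambda_{P,Q}$. By (a) and the law of large numbers,
$$\Lambda_{P_n,Q_n}(x,y)=\frac{|X_n\setminus R|}n\longrightarrow\mu([0,1]^2\setminus R).$$
This proves (b). For every pre-permuton we therefore have
$$\mu^{\rm incr}([0,x]\times[0,y])=\Lambda_{P,Q}(0,0)-\Lambda_{P,Q}(x,y),$$
so the tableaux determine $\mu^{\rm incr}$. ∎
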